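# Counting near the Local Lemma Threshold when Constraints Have Small Overlaps

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a constraint satisfaction problem in which each constraint is violated with probability at most $p$ and meets at most $D$ constraints. The Lovász local lemma supplies a solution when $pD\lesssim 1$, yet approximate counting is NP-hard already at $pD^2\gtrsim 1$. We prove that this square disappears when any two constraints share few variables. In particular, we give a deterministic approximation scheme and a sampler for linear $k$-CNF formulas of maximum degree $2^{k-O(k^{2/3})}$, and for $q$-colorings of linear $k$-uniform hypergraphs of maximum degree $q^{k-O(k^{2/3})}$. Both exponents are optimal up to the lower-order term.

The natural recursion for marginals contracts strongly, but it can only be followed for a bounded number of steps. We restart it with a step of variable length, classify the configurations that make this step long, and show that they are too rare to cancel the contraction.

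## 1 Introduction

### 1.1 Background

We are given variables with values in $[q]$ and constraints on at most $k$ variables each. A uniformly random assignment violates each constraint with probability at most $p$, and each constraint shares a variable with at most $D$ constraints, itself included. If $epD\le1$, a solution exists [EL75] and can be found efficiently [MT10]. The corresponding counting question asks when we can approximate the number of solutions, or sample one almost uniformly.

Moitra [Moi19] gave the first algorithm for general $k$-CNF formulas whose maximum variable degree $\Delta$ is exponential in $k$. A long sequence of improvements, including [GLLZ19, JPV21, HWY22, HWY23], led to the condition $pD^{2+o_q(1)}\lesssim1$ of Wang and Yin [WY24] for atomic constraints. A 2026 preprint of Liu, Wang, Yin, Zhang and Zhou, *A counting Lovász local lemma*, is reported to reach $pD^2\lesssim1$ for all alphabets. No general result can go further. Bezáková et al. [BGGGŠ19] proved NP-hardness for $k$-CNF formulas at $\Delta\ge5\cdot2^{k/2}$, and Galanis, Guo and Wang [GGW23] proved an analogue for hypergraph colorings.

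The constraints in these hard instances share half of their variables. At the other extreme are *linear* instances, where two constraints share at most one variable. There the known hardness begins only near the existence threshold: at $\Delta\ge5\cdot2^{k-1}+1$ for $k$-CNF formulas [QW24], and at $\Delta=O(kq^k\log q)$ for colorings [GGW23]. It has remained open whether linear instances can be counted and sampled essentially up to that point.

Several special cases suggest that they can. Hermon, Sly and Zhang [HSZ19] reached $\Delta\le c\,2^k/k^2$ for *monotone* linear formulas. Frieze and Anastos [FA17] sampled colorings of linear hypergraphs with $O_k(\Delta^{1/(k-1)})$ colors, provided that $q=\Omega(\log n)$. Chen et al. [CLWYY25] reached density $2^k/\mathrm{poly}(k)$ for *random* formulas, using their expansion. Without such assumptions the square persisted. For example, the bound of Feng, Guo and Wang [FGW22] for colorings of linear hypergraphs is $\Delta\le q^{(1/2-o(1))k}$.

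### 1.2 Our Results

We answer the question up to a lower-order term in the exponent, for arbitrary constraints.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Fix $q,D\ge2$, $k\ge t\ge1$ and $p$ such that, for some $\varepsilon\in(0,1]$,*
$$k\,q^{Ct/\varepsilon^2}\,p\,D^{1+\varepsilon}\le1 .$$
*Consider $n$-variable instances with parameters $q,k,p,D$ in which any two distinct constraints share at most $t$ variables. For every $\xi\in(0,1)$ we can, in time $(n/\xi)^{O(1)}$,*

1. *deterministically approximate the number of solutions within a factor $1\pm\xi$, and*
2. *output an assignment within total variation distance $\xi$ of a uniform solution.*

*The exponent of the running time depends on the fixed parameters.*

**Corollary 1.2.** *There is an absolute constant $C'$ such that both conclusions hold for $k$-CNF formulas (with $q=2$), and for proper $q$-colorings of $k$-uniform hypergraphs, whenever two clauses or edges overlap in at most $t$ places and*
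$$\Delta\le q^{\,k-C't^{1/3}k^{2/3}}.$$

To deduce this, take $p=q^{1-k}$, $D=k\Delta\le q^{2k}$ and $\varepsilon=(t/k)^{1/3}$. Thus the threshold is $\Delta=q^{(1-o(1))k}$ for linear instances, and the algorithm reaches it whenever $t=o(k)$. As far as we know, no earlier algorithm passes $q^{k/2}$ by an exponential factor for all linear formulas, or for colorings of all linear hypergraphs with fixed $q$.

The result is asymptotic in $k$, and we have not optimized the large constants. We do not reach $2^k/\mathrm{poly}(k)$, so [HSZ19] remains sharper for monotone linear formulas.

Our analysis has a parallel in the work of Chen and Moitra [CM18] on sampling graph colorings. They characterized the neighborhoods on which a one-step coupling gets stuck and showed that these neighborhoods are brittle. They then measured contraction at a random stopping time, using the variable-length couplings of [HV07]. Like them, we exploit the rarity of worst-case neighborhoods, but for a recursion in place of a coupling. We need no linear program, because our obstructions can be listed by hand.

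Where does the square come from? Algorithms in this area often assign variables one at a time, and freeze a constraint once its conditional violation probability reaches some level $b$. Keeping the local lemma valid seems to require $bD\lesssim1$. Keeping frozen constraints sparse requires $pD\lesssim b$. Together these give $pD^2\lesssim 1$.

The first requirement guards against all $D$ neighbors of a constraint being near level $b$ at once. With small overlaps, even a constant number of them rarely are. We therefore take $b$ close to $D^{-\varepsilon}$ and freeze the rare overloaded neighborhoods separately. This leaves only two kinds of obstruction.

Several ingredients are borrowed:

- Freezing goes back to Beck [Bec91], and was used for counting in [GLLZ19, JPV21].
- Isolating a variable by recursively assigning its surroundings is from [AJ22, HWY22, HWY23].
- The recursion in Section 3 is a constraint-by-constraint telescoping in the spirit of [Wei06, BGGGŠ19, WY24].
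- The packing in Section 5 adapts the trees of Alon [Alo91] and the 2-block-trees of [FGW22].
- The use of elementary symmetric polynomials in tail bounds is from [SSS95].

### 1.3 Organization

Section 2 fixes parameters and the freezing rule. Section 3 proves that a bounded number of steps of the recursion contract. Section 4 defines the variable-length step and reduces the error of the algorithm to a question about a random walk. Section 5 analyzes this walk and proves Theorem 1.1. Appendix A checks the numerical inequalities.

## 2 Preliminaries

We identify an instance $\Phi$ with its set of constraints, and discard variables that occur in none. There are at most $nD$ constraints. Write $c\sim c'$ if $c$ and $c'$ share a variable, so that $c\sim c$, and let $N(c)=\{c':c'\sim c\}$. Distances and connectivity refer to this graph. A ball of radius $r$ contains at most $D^r$ constraints.

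For a partial assignment $\tau$, let $c^\tau$ be $c$ with the values of $\tau$ substituted, and define $I^\tau$ likewise for a family $I$. Adjacency always refers to the original constraints.

Under a uniformly random assignment, let $w(c)$ be the probability that $c$ is violated, and let $P(I)$ be the probability that all of $I$ is satisfied. Substituting a value for one variable multiplies $w(c)$ by at most $q$. Averaging over the $q$ values leaves $w(c)$ unchanged.

### 2.1 Parameters

Set
$$s=\lceil100/\varepsilon\rceil,\qquad \theta=s^2,\qquad Q=q^t,\qquad \Lambda=Q^\theta\lceil D^{1/s}\rceil,\qquad b=\Lambda^{-40}/k,$$
$$\eta=Q^{\theta+1}q^2\theta b,\qquad \gamma=16(16\eta)^\theta,\qquad M=40ks\theta D^{s+6},\qquad \kappa=2DQ^\theta p/b .$$

**Observation 2.1.** *With $C=2\cdot10^6$, the hypothesis of Theorem 1.1 implies:*

- (a) $Dp<b\le Q^{-\theta}$;
- (b) $32k\eta\le1$ and $4(\theta+1)\eta\le1$;
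- (c) $2\gamma M\le e^{-3}$;
- (d) $(20D)^{s+5}(\kappa/D)^s\le e^{-2}$ and $(20D)^{s+7}\kappa^\theta\le e^{-2}$.

### 2.2 The Local Lemma

We use the local lemma in the following standard form [AS16, Lemma 5.1.1 and its proof]. Suppose that numbers $y_c\in[0,1)$ satisfy $w(c)\le y_c\prod_{c'\sim c,\,c'\ne c}(1-y_{c'})$ for all $c$. Then, conditioned on any set of other constraints being satisfied, $c$ is violated with probability at most $y_c$.

Call a family $I$ *light* if it arises from $\Phi$ by deletions and substitutions, and $\sum_{c'\in I,\,c'\sim c}w(c')\le\eta$ for every $c\in\Phi$. Taking $y_c=2w(c)$ gives the following.

**Lemma 2.2.** *If $I$ is light and $I_0\subseteq I$, then $P(I)>0$ and*
$$1-2\sum_{c\in I\setminus I_0}w(c)\;\le\;\frac{P(I)}{P(I_0)}\;\le\;1 .$$

### 2.3 Freezing

**Definition 2.3.** For a partial assignment $\tau$, let
$$x_\tau(c)=\min\{1,\,w(c^\tau)/b\},\qquad L_\tau(c)=\sum_{c'\sim c}x_\tau(c').$$
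The constraint $c$ is *live* if $w(c^\tau)>0$, *hot* if $x_\tau(c)=1$, and *overloaded* if $L_\tau(c)\ge\theta$. A variable is *frozen* if it lies in a hot constraint, or in a constraint adjacent to an overloaded one.

We call $\tau$ *admissible* if it can be built from the empty assignment one variable at a time, never assigning a variable that is currently frozen.

**Lemma 2.4.** *As an admissible assignment is built, hot constraints stay hot, overloaded constraints stay overloaded, and frozen variables stay frozen. Every admissible $\tau$ satisfies $\sum_{c'\sim c}w(c'^{\,\tau})\le q^2\theta b$ for all $c$.*

*Proof.* Once $c$ is hot, none of its variables is assigned. Once $c$ is overloaded, no variable of a constraint in $N(c)$ is assigned. This proves the first claim.

Initially nothing is hot or overloaded, since $Dp<b$. The quantity $w(c^\tau)$ changes only while it is below $b$, and $L_\tau(c)$ changes only while it is below $\theta$. Each step multiplies them by at most $q$. Hence $w(c^\tau)\le qb\,x_\tau(c)$ and $L_\tau(c)\le q\theta$, and the bound follows. ∎

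In particular, $P(\Phi^\tau)>0$ for admissible $\tau$. The marginal of an unassigned variable $v$, in a uniform solution extending $\tau$, is
$$m_{\tau,v}(a)=\frac1q\cdot\frac{P(\Phi^{\tau,\,v=a})}{P(\Phi^\tau)}. \tag{1}$$

Call a distribution on $[q]$ *balanced* if all its entries are at most $(1+\frac1{2k})/q$. A *balanced process* starts from the empty assignment. At each step it either stops or selects an unassigned variable that is not frozen. It then draws the value of that variable from a distribution that is balanced conditionally on the past. Its choices may depend on the past and on auxiliary randomness.

## 3 A Recursion That Contracts for a While

### 3.1 Local Variants

The recursion leaves the class of instances $\Phi^\tau$, but only in a small region.

**Definition 3.1.** A *seed* is a connected set $A$ of at most $\theta+1$ constraints. Let $\tau$ be admissible, and let $S$ be a set of unassigned variables covered by a seed. A *$(\tau,S)$-variant* is a family $J$ obtained from $\Phi^\tau$ by

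- deleting some constraints that meet $S$, and
- substituting, in each remaining constraint, values for at most $(\theta+1)t$ variables of $S$.

We write $R_\tau(J)=P(J)/P(\Phi^\tau)$.

If $\tau'\supseteq\tau$ is admissible and leaves $S$ unassigned, then $J^{\tau'}$ is a $(\tau',S)$-variant.

**Lemma 3.2.** *Every $(\tau,S)$-variant $J$ is light, and $R_\tau(J)\in[\frac12,2]$.*

*Proof.* The substitutions multiply each violation probability by at most $Q^{\theta+1}$, so $J$ is light by Lemma 2.4.

Let $I_0$ consist of the constraints of $\Phi^\tau$ that miss $S$. Every other constraint is adjacent to a member of the seed. Their total violation probability, in $J$ or in $\Phi^\tau$, is therefore at most $(\theta+1)\eta\le\frac14$. By Lemma 2.2, both $P(J)/P(I_0)$ and $P(\Phi^\tau)/P(I_0)$ lie in $[\frac12,1]$. ∎

### 3.2 Contraction

For each variable $v$, fix a constraint $c_v$ containing it.

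**Lemma 3.3.** *Let $\tau$ be admissible and $v$ unassigned. We can compute a nonempty list of $O(1)$ triples $(J,S,A)$, where $A\ni c_v$ is a seed covering $S$ and $J$ is a $(\tau,S)$-variant, with the following property. Given any estimate $\hat R\in[\frac12,2]$ of $R_\tau(J)$ for each triple, we can compute a balanced distribution $\hat m$ such that*
$$\|\hat m-m_{\tau,v}\|_1\le\gamma\,\delta,$$
*where $\delta$ is the largest of the errors $|\hat R-R_\tau(J)|$.*

*Proof.* For a family $I$ and an assignment $\alpha$ to a set $U$ of variables, let $F(I,\alpha)=P(I^\alpha)/P(I)$. Let $c_1,\dots,c_d$ be the constraints of $I$ that still contain a variable of $U$. Let $I_i$ consist of the other constraints of $I$ together with $c_1,\dots,c_{i-1}$. Since $I_1^\alpha=I_1$, telescoping gives
$$F(I,\alpha)=\prod_{i=1}^d\frac{1-r(c_i^\alpha\mid I_i^\alpha)}{1-r(c_i\mid I_i)},\qquad r(c\mid J)=\sum_\beta q^{-|\beta|}F(J,\beta). \tag{2}$$
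Here $r(c\mid J)$ is the probability that $c$ is violated given that $J$ is satisfied. The sum ranges over the violating assignments $\beta$ to the remaining variables of $c$.

Unfold (2) to depth $\theta$ from the $q$ roots $(\Phi^\tau,v=a)$. The resulting forest has bounded size.

A node $(I,\alpha)$ at depth $j$ is reached through constraints $a_1,\dots,a_j$, all of which have been deleted from $I$. Put $a_0=c_v$. Then $a_i\sim a_{i-1}$, and $\alpha$ assigns variables of $a_j$. Let $A=\{a_0,\dots,a_j\}$, and let $S$ be the set of variables of these constraints that $\tau$ leaves unassigned.

Every constraint deleted or altered along the way meets $S$. A constraint of $I$ shares at most $t$ variables with each of $a_1,\dots,a_j$, so it receives at most $1+jt$ substitutions in $I$ or $I^\alpha$. Hence $I$ and $I^\alpha$ are $(\tau,S)$-variants. By Lemma 3.2, $F(I,\alpha)\in[\frac14,4]$. Since all $c_i$ are adjacent to $a_j$, the same lemma gives
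$$\sum_i w(c_i)\le\eta,\qquad \sum_i w(c_i^\alpha)\le\eta. \tag{3}$$

The list consists of the triples for $I$ and $I^\alpha$ over all nodes at depth $\theta$. To make it nonempty, we also include $(\Phi^\tau,\{v\},\{c_v\})$.

At depth $\theta$, estimate $F=R_\tau(I^\alpha)/R_\tau(I)$ by the ratio of the given estimates. This ratio lies in $[\frac14,4]$, and its logarithm has error at most $4\delta$. Now evaluate (2) upward.

Suppose that the estimates at the children of a node lie in $[\frac14,4]$ and have logarithmic error at most $\delta'$. For a constraint $c$ appearing in (2), both $r$ and its estimate $\hat r$ are at most $4w(c)\le\frac12$, and $|\hat r-r|\le4w(c)\delta'$. So $\log(1-\hat r)$ has error at most $8w(c)\delta'$. By (3), the estimate at the node has logarithmic error at most $16\eta\delta'$, and it lies in $[1-4\eta,(1-4\eta)^{-1}]\subseteq[\frac14,4]$.

The roots therefore have logarithmic error at most $4(16\eta)^\theta\delta$. Normalize their estimates to obtain $\hat m$. By (1), normalizing at most doubles the logarithmic error. The inequality $|y-y'|\le(y+y')|\log(y/y')|$ then gives $\|\hat m-m_{\tau,v}\|_1\le16(16\eta)^\theta\delta$.

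Finally, $\hat m(a)\le(1-4\eta)^{-2}/q\le(1+16\eta)/q$, so $\hat m$ is balanced. ∎

We cannot simply unfold further, because each level may multiply a violation probability by $Q$. Instead we express $R_\tau(J)$ in terms of marginals under admissible assignments, to which Lemma 3.3 applies afresh.

## 4 Restarting the Recursion at a Stopping Time

### 4.1 The Variable-Length Step

We assign variables around $S$ until it is cut off from the rest of the instance. Fix an integer $N_0\ge1$. The following procedure estimates $R_\tau(J)$. Its inputs are an admissible $\tau$, a set $K$ of unassigned variables, a $(\tau,S)$-variant $J$ with $S\subseteq K$, and a budget $N\le N_0$. Ties are broken in a fixed order.

**Seal$(\tau,J,K,N)$:**

1. If $N=0$ or $|K|>N_0$, return $1$. We say that the call *fails*.
2. Otherwise, suppose that some live constraint meeting $K$ has an unassigned variable $v\notin K$ that is not frozen. Compute $\hat m$ by Lemma 3.3, using the estimate $\mathrm{Seal}(\tau,J',S',N-1)$ for each listed triple $(J',S',A')$. Return
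$$\sum_{a\in[q]}\hat m(a)\,\mathrm{Seal}(\tau\cup\{v=a\},\,J^{v=a},\,K,\,N-1).$$
3. Otherwise, suppose that some live constraint $c$ meeting $K$ has an unassigned variable outside $K$. Add all unassigned variables of $c$ to $K$, and return $\mathrm{Seal}(\tau,J,K,N)$. We call $c$ a *link*.
4. Otherwise, compute $R_\tau(J)$ exactly by enumerating the assignments to $K$.

To justify Step 4, note that the constraints missing $K$ are the same in $J$ and $\Phi^\tau$. A constraint that meets $K$ and is not live is identically true in $\Phi^\tau$, and so is its counterpart in $J$, if it has one. All remaining constraints depend only on $K$. The part outside $K$ therefore cancels in $R_\tau(J)$.

By induction and Lemma 3.2, every output lies in $[\frac12,2]$.

Step 2 makes $O(1)$ calls with a smaller budget. Step 3 occurs at most $N_0+1$ times in a row, and Step 4 enumerates at most $q^{N_0}$ assignments. Each output is thus given by an arithmetic formula of size $e^{O(N_0)}$, and exact rational arithmetic takes time $e^{O(N_0)}\mathrm{poly}(n)$.

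### 4.2 Reduction to a Random Walk

Define the *error* of a call to be the distance between its output and $R_\tau(J)$. We follow the error along a random walk down the tree of calls.

- At Step 2, with probability $1/M$ the walk *jumps* to a call $\mathrm{Seal}(\tau,J',S',N-1)$ of largest error. Otherwise it draws $a$ from $\hat m$ and moves to the call that assigns $v=a$.
- At Step 3, it moves to the unique child.
- At Step 1 it stops and *fails*. At Step 4 it stops without failing.

Let $\ell$ be the number of jumps.

**Lemma 4.1.** *The error of a call with budget $N_0$ is at most*
$$e^{2N_0/M}\;\mathbb E\big[\mathbf 1_{\mathrm{fail}}\,(2\gamma M)^\ell\big].$$

*Proof.* The error is at most $1$ at Step 1, is unchanged at Step 3, and is $0$ at Step 4. At Step 2, equation (1) gives
$$R_\tau(J)=\sum_a m_{\tau,v}(a)\,R_{\tau\cup\{v=a\}}(J^{v=a}).$$
Each ratio on the right is at most $2$. By Lemma 3.3, the error is therefore at most
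$$\sum_a\hat m(a)\,\mathrm{err}(\text{call assigning }v=a)\;+\;2\gamma\,\mathrm{err}(\text{target of the jump}).$$
Give each assignment the weight $(1-1/M)^{-1}$ and each jump the weight $2\gamma M$. By induction, the error is at most the expectation of $\mathbf 1_{\mathrm{fail}}$ times the product of the weights. The walk makes at most $N_0$ assignments, and $(1-1/M)^{-N_0}\le e^{2N_0/M}$. ∎

Since $2\gamma M\le e^{-3}$, walks with many jumps contribute little. It remains to show that a walk with few jumps is unlikely to fail.

## 5 Long Steps Are Rare

Fix a constraint $c_0$, and let $\tau$ be the outcome of a balanced process. Choose a triple $(J,S,A)$, possibly depending on that outcome, such that $A\ni c_0$ is a seed covering $S$ and $J$ is a $(\tau,S)$-variant. Start the walk at $\mathrm{Seal}(\tau,J,S,N_0)$, and put $y=N_0/M$. Probabilities below are over both $\tau$ and the walk.

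**Lemma 5.1.** $\Pr[\text{the walk fails and }\ell<y]\le3e^{17\theta D}e^{-3y}$.

Let $\tau^*$ be the assignment at the end of the walk. The initial process followed by the assignments of the walk is again a balanced process. From now on, *hot* and *overloaded* refer to $\tau^*$. By Lemma 2.4, this includes every constraint that had the property earlier.

### 5.1 Classifying the Obstructions

The jumps divide the walk into $\ell+1$ *phases*, each with its own seed. Let $\mathcal U$ be the set of all seed members and links. Three facts follow from the procedure.

- **(F1)** In each phase, $K$ is covered by the seed and links of that phase. Each link is adjacent to a seed member or an earlier link of the phase.
- **(F2)** The seed of the next phase contains a constraint within distance $2$ of a seed member or link of the current phase. Indeed, it contains $c_v$, and $v$ lies in a constraint meeting $K$.
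- **(F3)** If the walk fails and $\ell<y$, then $|\mathcal U|\ge N_0/(2kD)$.

For (F3), note that either $|K|>N_0$ or the walk assigns $N_0-\ell\ge N_0/2$ distinct variables. By (F1), we have $|K|\le k|\mathcal U|$, and the walk assigns at most $kD|\mathcal U|$ variables.

**Lemma 5.2.** *A link that is not adjacent to the seed of its phase is either hot or within distance $2$ of an overloaded constraint.*

*Proof.* Consider the moment when $c$ is used as a link. Step 2 does not apply, so each unassigned variable of $c$ is frozen or lies in $K$. For the same reason, every variable added to $K$ by an earlier link of the phase is frozen. Since $c$ misses the seed, all its unassigned variables are frozen.

Suppose that $c$ is not hot at this moment. Its violation probability is positive and less than $b\le q^{-t\theta}$, so it has more than $t\theta$ unassigned variables. If one of them lies in a constraint adjacent to an overloaded constraint, we are done. Otherwise each lies in a hot constraint other than $c$. Each such constraint covers at most $t$ of them. So $c$ has at least $\theta$ hot neighbors and is itself overloaded. ∎

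**Definition 5.3.** An *obstruction* is one of the following:

- a *hot path*, meaning an induced path of $s$ hot constraints, whose *footprint* is the path itself;
- an overloaded constraint $c$, whose *footprint* is $N(c)$.

Obstructions are *separated* if their footprints are pairwise at distance at least $2$.

**Lemma 5.4.** *There is a separated collection of $u_1$ hot paths and $u_2$ overloaded constraints, and a connected set $T$ containing them and $c_0$, such that*
$$|T|\le(s+5)u_1+(s+7)u_2+8\theta(\ell+1), \tag{4}$$
$$|\mathcal U|\le D^{s+3}\big(2\theta(\ell+1)+sD(u_1+u_2)\big). \tag{5}$$

*Proof.* We build a set $W$, initially empty, by processing the phases in order. For each phase, first add its seed to $W$. Then, for as long as possible, choose an obstruction that is separated from those already chosen and is either

- a hot path with an endpoint within distance $5$ of $W$, or
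- an overloaded constraint within distance $s+6$ of $W$,

and add its footprint to $W$.

We claim that every link of the phase is now within distance $s+3$ of $W$. Suppose not. By (F1), some sequence of adjacent links leads from the seed to distance $s+4$ from $W$. It contains a segment that starts at distance $5$, ends at distance $s+4$, and stays between these distances.

Take a shortest path between the ends of this segment that uses only its members. This path is induced and has at least $s$ members. Lemma 5.2 applies to all of them.

If one member is within distance $2$ of an overloaded constraint $c'$, then the distance from $c'$ to $W$ lies in $[3,s+6]$. So $N(c')$ is at distance at least $2$ from $W$, and $c'$ could have been chosen. Otherwise the first $s$ members form a hot path that could have been chosen. Both cases are contradictions, which proves the claim.

At the end, $|W|\le2\theta(\ell+1)+sD(u_1+u_2)$. Together with the claim, this gives (5).

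We build $T$ alongside $W$. Insert each seed, each hot path and each overloaded constraint when it is chosen, and join it to the existing set by a shortest path. Every member of $W$ is then within distance $1$ of $T$.

A hot path adds at most $s+5$ constraints to $T$, and an overloaded constraint adds at most $s+7$. By (F2) and the claim, each later seed is within distance $s+6$ of $T$. So each seed adds at most $(s+5)+(\theta+1)\le8\theta$ constraints. This gives (4). ∎

### 5.2 The Probability of an Obstruction

**Lemma 5.5.** *Let $\mathcal T$ be a fixed set of constraints containing $h$ adjacent pairs of distinct constraints. Then*
$$\mathbb E\prod_{c\in\mathcal T}x_{\tau^*}(c)\le(2p/b)^{|\mathcal T|}\,Q^{h}.$$

*Proof.* Let $j_v$ be the number of constraints of $\mathcal T$ that contain $v$. Suppose that a variable $v$ with $j_v\ge1$ receives a balanced value. Then $\prod_{c\in\mathcal T}w(c^\tau)$ grows in conditional expectation by a factor of at most
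$$g_v=\Big(1+\frac1{2k}\Big)q^{\,j_v-1}.$$
To see this, bound $j_v-1$ of the affected factors by $q$ times their old values, and average the last one.

It follows that
$$\prod_{c\in\mathcal T}w(c^\tau)\prod_{v\text{ unassigned},\ j_v\ge1}g_v$$
is a supermartingale. We have $\sum_v(j_v-1)_+\le\sum_v\binom{j_v}2\le th$ and $(1+\frac1{2k})^k\le2$, so its initial value is at most $(2p)^{|\mathcal T|}Q^h$. The result follows because $g_v\ge1$ and $x_\tau(c)\le w(c^\tau)/b$. ∎

**Lemma 5.6.** *Fix $u_1$ induced paths of $s$ constraints and $u_2$ further constraints, whose footprints would be separated. The probability that all the paths are hot and all $u_2$ constraints are overloaded is at most $(\kappa/D)^{su_1}\kappa^{\theta u_2}$.*

*Proof.* If numbers in $[0,1]$ have sum at least $\theta$, then their $\theta$-th elementary symmetric polynomial is at least $1$. Indeed, moving two fractional entries apart while keeping their sum does not increase this polynomial, so we reduce to the case in which $\theta$ entries equal $1$. Hence
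$$\mathbf 1[c\text{ is overloaded}]\le\sum_{\substack{\mathcal T\subseteq N(c)\\|\mathcal T|=\theta}}\ \prod_{c'\in\mathcal T}x_{\tau^*}(c').$$

Multiply these bounds together with the factors $x_{\tau^*}(c)$ along the paths, expand, and apply Lemma 5.5. No adjacent pair joins two different footprints. Each path contributes at most $(2Qp/b)^s\le(\kappa/D)^s$. Each overloaded constraint contributes at most $D^\theta(2p/b)^\theta Q^{\theta^2}=\kappa^\theta$. ∎

*Proof of Lemma 5.1.* Suppose that the walk fails and $\ell<y$. By (F3), (5) and the definition of $M$,
$$u_1+u_2\ \ge\ \frac{N_0}{2ksD^{s+5}}-\theta(\ell+1)\ \ge\ u_0,\qquad\text{where } u_0=20\theta Dy-\theta(y+1).$$

In a graph of maximum degree at most $D$, a given vertex lies in at most $(eD)^j$ connected sets of size $j$ [BCKL13]. Label each member of $T$ as a member of a hot path, a chosen overloaded constraint, or neither. By separation, the labels determine the obstructions. The number of labelled sets of size at most $z$ is at most $\sum_{j\le z}(3eD)^j\le(20D)^z$.

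By (4), Lemma 5.6 and Observation 2.1(d), the probability in question is at most
$$(20D)^{8\theta(y+1)}\sum_{u_1+u_2\ge u_0}e^{-2(u_1+u_2)}\ \le\ 3\,e^{16\theta D(y+1)-u_0}.$$
Here we used $\log(20D)\le2D$ and $\sum_{u_1,u_2\ge0}e^{-u_1-u_2}\le3$. The exponent is at most $17\theta D-3\theta Dy\le17\theta D-3y$. ∎

Now split the expectation in Lemma 4.1 according to whether $\ell\ge y$. Using $2\gamma M\le e^{-3}$ and Lemma 5.1, we obtain
$$\mathbb E\big[\text{error of }\mathrm{Seal}(\tau,J,S,N_0)\big]\le\zeta,\qquad\text{where }\zeta=4e^{17\theta D}e^{-N_0/M}. \tag{6}$$

*Proof of Theorem 1.1.* Choose $N_0=O(\log(n/\xi))$ so that $\zeta\le\xi/(20nD)$. Each call then takes time $(n/\xi)^{O(1)}$.

**Counting.** Order the constraints, and let $\Phi_i$ consist of the first $i$ of them, the last being $c_i$. Each $\Phi_i$ satisfies our hypotheses, and the number of solutions is
$$q^n\prod_i\frac{P(\Phi_i)}{P(\Phi_{i-1})}.$$
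Take $\Phi_i$ as the base instance. Then $\Phi_{i-1}$ is an $(\emptyset,S)$-variant, where $S$ is the set of variables of $c_i$. Since $\tau=\emptyset$ is deterministic, (6) shows that Seal computes $P(\Phi_{i-1})/P(\Phi_i)\in[\frac12,2]$ with error at most $\zeta$. There are at most $nD$ factors, so the product is correct within a factor $1\pm\xi$.

**Sampling.** Go through the variables in a fixed order, skipping those that are frozen. For each other variable $v$, compute $\hat m$ by Lemma 3.3, using Seal with budget $N_0$ for the estimates, and draw the value of $v$ from $\hat m$. This is a balanced process.

For each $v$, apply (6) with $c_0=c_v$ to the listed triple of largest error. This gives $\mathbb E\|\hat m-m_{\tau,v}\|_1\le\gamma\zeta\le\zeta$. By a step-by-step coupling, our process agrees with the one that uses exact marginals, except with probability $n\zeta$.

At the end, every unassigned variable is frozen. Join two unassigned variables if they lie in a common live constraint. If all components have at most $N_0$ variables, sample each one exactly by enumeration. Otherwise output an arbitrary assignment. The process with exact marginals, followed by exact sampling of the components, would produce a uniform solution.

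It remains to bound the probability of a large component. For a constraint $c$, start the walk from the seed $\{c\}$, with $S$ the unassigned variables of $c$ and $J=\Phi^\tau$. Step 2 never applies, so $\ell=0$, and the walk fails if a component meeting $c$ has more than $N_0$ variables. By Lemma 5.1 this has probability at most $\zeta$.

The total error is therefore at most $n\zeta+nD\zeta\le\xi/2$. The remaining $\xi/2$ covers the implementation of the random draws with fair bits. ∎

## Appendix A: Proof of Observation 2.1

Since $100/\varepsilon\le s\le101/\varepsilon$,
$$\Lambda^{100}\le2^{100}q^{100ts^2}D^{100/s}\le q^{Ct/\varepsilon^2}D^\varepsilon .$$
The hypothesis therefore gives $kDp\Lambda^{100}\le1$, that is, $Dp/b\le\Lambda^{-60}$. We also use
$$2,\ q,\ \theta,\ Q^\theta\le\Lambda,\qquad D\le\Lambda^s,\qquad D^s\le\Lambda^\theta .$$

**(a)** This is immediate from $Dp/b\le\Lambda^{-60}$ and $b\le\Lambda^{-1}$.

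**(b)** We have $\eta\le\Lambda^5b=\Lambda^{-35}/k$, which gives both inequalities.

**(c)** Using $1280\le\Lambda^{11}$, $s\theta\le\Lambda^2$ and $D^{s+6}\le\Lambda^{7\theta}$,
$$2\gamma M=1280\,ks\theta D^{s+6}(16\eta)^\theta\le\Lambda^{13+7\theta+4\theta-35\theta}\le\Lambda^{-11}\le e^{-3}.$$

**(d)** We have $\kappa\le\Lambda^{-58}$ and $20\le\Lambda^5$. Hence
$$(20D)^{s+5}(\kappa/D)^s\le(20^6\Lambda^5\kappa)^s\le\Lambda^{-23s},\qquad (20D)^{s+7}\kappa^\theta\le(20^8\Lambda^8\kappa)^\theta\le\Lambda^{-10\theta}.$$
Both are at most $e^{-2}$. ∎
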